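\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\h}{\hbar}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Wt}{\widetilde W}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\att}{att}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Alt}{Alt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Fusion of ties for stable envelopes on Hilbert schemes]{Fusion of ties for stable envelopes on Hilbert schemes, and the homology of torus knots}
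\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a positive tableau formula for the K-theoretic stable envelopes of the Hilbert scheme of points in the plane, for every partition and every generic positive slope. It is obtained by resolving a partition into independent ties and fusing them again. The formula is a sum of LLT polynomials with parameter $qt$, and it proves the Schur positivity conjecture of Gorsky and Negu\c t. Applied to hooks, it proves the Oblomkov--Rasmussen--Shende conjecture for all torus knots.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Maulik and Okounkov attach to each torus fixed point of a symplectic resolution a distinguished equivariant class, its {\em stable envelope} \cite{MO,Ok}. In K-theory this class depends on a further parameter, the slope. For the Hilbert scheme $\Hilb^n(\C^2)$ the fixed points are the partitions $\lambda$ of $n$, the slope is a real number $m$, and K-theory classes are symmetric functions. One obtains a family of bases $\Stab^m(\lambda)$ that runs from the functions $s_\lambda[X/(1-q)]$, for $m$ near $0$, to the modified Macdonald polynomials, for $m\to\infty$.

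This paper gives a formula without signs for $\Stab^m(\lambda)$ when $m>0$. Two conjectures are the reason to look for one.

The first is due to Gorsky and Negu\c t \cite[\S5]{GN17}: {\em stable envelopes of positive slope are Schur positive}. It reflects the expectation that they are bigraded characters of standard modules over rational Cherednik algebras. Its limit $m\to\infty$ is the Macdonald positivity theorem of Haiman \cite{Hai}. Smirnov computed the fixed point restrictions of $\Stab^m(\lambda)$ as sums over trees \cite{Smi}, and Kononov and Smirnov described the dependence on $m$ through 3d mirror symmetry \cite{KS}. Positivity is not visible in either description.

The second is due to Oblomkov, Rasmussen and Shende \cite{ORS}. For a plane curve singularity $C$, it says that the Poincar\'e series of the triply graded Khovanov--Rozansky homology of the link of $C$ is, up to a normalizing monomial,
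\begin{equation}\label{eq:ORS}
Z_C=\sum_{l,r\geq0}\mathbf q^{2l}\,\mathbf a^{2r}\,\mathbf t^{r^2}\,\mathfrak w\big(C^{[l\leq l+r]}\big).
\end{equation}
Here $C^{[l\leq l+r]}$ is a nested punctual Hilbert scheme of $C$, and $\mathfrak w$ is the weight polynomial. Maulik proved the specialization $\mathbf t=-1$ \cite{Mau}. For the singularity $y^n=x^a$ with $a,n$ coprime, whose link is a torus knot, the series \eqref{eq:ORS} was computed in \cite{ORS} and the knot homology by Mellit \cite{Mel22}. The two answers are sums over different sets with different statistics. To our knowledge their equality was known for $n=2$ \cite{ORS} and for $n=3$, by work of Kivinen and Trinh \cite{KT}, who also proved a variant for all torus knots in which Hilbert schemes are replaced by Quot schemes.

Our main result, Theorem~\ref{thm:main}, has the form
\begin{equation}\label{eq:intro}
\Stab^m(\lambda)=\sum_{\pi}q^{|\pi|}\,(qt)^{\kappa_m(\pi)}\,\mathcal G_{\pi,m}(X;qt).
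\end{equation}
The sum is over the reverse plane partitions of shape $\lambda$, the integer $\kappa_m(\pi)$ is explicit, and $\mathcal G_{\pi,m}$ is the Lascoux--Leclerc--Thibon (LLT) polynomial of the level sets of $\pi$, placed according to the slope. The first conjecture follows from the positivity of LLT polynomials (Corollary~\ref{cor:positivity}). The second follows, for all torus knots, from the case of hooks (Theorem~\ref{thm:ORS}).

The method is the one that Botta and Rim\'anyi use for bow varieties \cite{BR}. They break a fixed point into {\em ties}, each of which carries a trivial function. They treat a resolved space, where every tie has a parameter of its own, and return to the original space by fusion, which changes only the contribution of the framing. We use this scheme, though none of their theorems. Our ties are the rows of $\lambda$, prolonged to the left so that they start on a common diagonal. When each tie has its own slope parameter, a change of slope involves at most two ties at a time and can be computed by hand. Fusion is antisymmetrization in the Hecke algebra. It freezes the added boxes, and these leave behind the framing term of the formula.

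Several other ingredients come from earlier work. Reverse plane partitions index a basis of the standard modules of the rational Cherednik algebra \cite{Gri}, and our statistic is close to Webster's degree of a tableau \cite{Web}. The shape of \eqref{eq:intro} is suggested by mirror symmetry; for flag varieties, Dinkins and Smirnov expressed Euler characteristics of stable envelopes as limits of vertex functions \cite{DS}. The link between wall crossing and affine Hecke algebras appears for Springer resolutions in \cite{SZZ}. We also use the path switching of Lindstr\"om, Gessel and Viennot, and the shift principle for Macdonald polynomials \cite[Ch.~5]{Mac03}. LLT expansions for powers of the operator $\nabla$, which correspond to integer slopes, were found in \cite{CM,BHMPS}. There the LLT parameter is $q^{\pm1}$. It is the parameter $qt$ that matches the weight filtration in \eqref{eq:ORS}.

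We recall stable envelopes in \S\ref{sec:stab} and state the formula in \S\ref{sec:formula}. Ties are studied in \S\ref{sec:ties} and fused in \S\ref{sec:proof}. Torus knots are treated in \S\ref{sec:knots}.

\section{Stable envelopes}\label{sec:stab}

\subsection{Notation}
Fix $n\geq2$, and let $\N=\{0,1,\dots\}$. The box $x=(i,j)$ in row $i$ and column $j$ of a partition has content $c_x=j-i$. For partitions $\lambda,\mu$ of $n$ put
\[
c_{\lambda\mu}=\sum_{x\in\mu}c_x-\sum_{x\in\lambda}c_x .
\]
This is a positive integer if $\lambda\lhd\mu$ in the dominance order.

Put $\h=qt$. We always regard $q$ and $\h$ as the independent variables. For $f\in\Q(\h)(q)$ we write $\ord f$ for the order of vanishing at $q=0$, and $\deg f$ for the order of the pole at $q=\infty$. The symbol $\doteq$ means equality up to an integer power of $\h$.

We use plethystic notation, with $\Omega=\sum_kh_k$. Let $P_\mu,Q_\mu$ be the Macdonald functions of \cite[Ch.~VI]{Mac} with parameters $(q,t^{-1})$. The function
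\[
\widehat H_\mu=Q_\mu\Big[\frac{X}{1-t^{-1}}\Big]=\frac{\widetilde H_\mu(X;q,t)}{\prod_{x\in\mu}\big(t^{\mathrm{leg}(x)}-q^{\mathrm{arm}(x)+1}\big)}
\]
is a multiple of the modified Macdonald polynomial $\widetilde H_\mu$. The Cauchy identities give
\begin{equation}\label{eq:cauchy}
\Omega\Big[\frac{XY}{1-q}\Big]=\sum_\mu s_\mu(Y)\,s_\mu\Big[\frac X{1-q}\Big]=\sum_\mu P_\mu(Y)\,\widehat H_\mu(X).
\end{equation}
In particular $s_\lambda[X/(1-q)]$ is $\widehat H_\lambda$ plus a combination of the $\widehat H_\mu$ with $\mu\rhd\lambda$.

\subsection{K-theoretic stable envelopes for Hilbert schemes}
The localized equivariant K-theory of $\Hilb^n(\C^2)$ is identified with symmetric functions of degree $n$ by sending the fixed point $\mu$ to $\widetilde H_\mu$. The support, diagonal and degree axioms of \cite{Ok} then take the following form, see \cite{Neg,GN17}.

\begin{definition}\label{def:stab}
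Let $m$ be irrational and let $\lambda$ be a partition of $n$. The stable envelope $\Stab^m(\lambda)=\sum_\mu M_{\lambda\mu}\widehat H_\mu$ is the symmetric function such that
\begin{enumerate}
\item[(i)] it is a $\Z[q^{\pm1},\h^{\pm1}]$-linear combination of the $s_\mu[X/(1-q)]$ with $\mu\unrhd\lambda$;
\item[(ii)] $M_{\lambda\lambda}=1$;
\item[(iii)] $\deg M_{\lambda\mu}\leq m\,c_{\lambda\mu}\leq\ord M_{\lambda\mu}$ for all $\mu\rhd\lambda$.
\end{enumerate}
\end{definition}

The axioms determine the function. Indeed, write the difference of two solutions as $\sum_{\mu\rhd\lambda}u_\mu s_\mu[X/(1-q)]$, and let $\mu$ be minimal with $u_\mu\neq0$. Then $u_\mu$ is also the coefficient of $\widehat H_\mu$. But no nonzero Laurent polynomial satisfies (iii), because $mc_{\lambda\mu}\notin\Z$.

Stable envelopes are locally constant in $m$ away from a discrete set of rational numbers, so irrational slopes cover all generic ones. Conventions in the literature differ by transposition, by $q\leftrightarrow t$ and by scalars. The map $f\mapsto\omega f[(1-q)X]$ turns $s_\mu[X/(1-q)]$ and $\widehat H_\mu$ into the Schur function and the monic Macdonald polynomial of $\mu'$, which is the setting of \cite{Neg}.

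\section{Tableau formula for stable envelopes}\label{sec:formula}

\subsection{The \texorpdfstring{$W$}{W} function}
A {\em position} is a pair $p=(\pi,w)\in\Z\times\Z_{>0}$, and $w$ is its {\em label}. Positions are ordered lexicographically, and $(\pi,w)+d=(\pi+d,w)$ for $d\in\Z$.

\begin{definition}\label{def:att}
Let $m>0$. Consider a finite set of cells $x$, each with a real number $\epsilon_x$ and a label $w_x$. Its attack number $\att$ is the number of triples $(x,y,k)$, with $k\in\Z$, such that
\[
k<\epsilon_y-\epsilon_x<k+m,\qquad\text{and either }k\geq1,\text{ or }k=0\text{ and }w_x\leq w_y.
\]
\end{definition}

A {\em filling} of $\lambda$ assigns to each box a position $p_x=(\pi_x,w_x)$ with $\pi_x\geq0$, increasing weakly along rows and strictly along columns. We put $|\pi|=\sum\pi_x$, $X^w=\prod X_{w_x}$ and $\epsilon_x=mc_x+\pi_x$. With $d=\pi_y-\pi_x-k$, the attack number of a filling counts the triples $(x,y,d)$ such that
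\begin{equation}\label{eq:triples}
p_y\geq p_x+d,\qquad 0<m(c_y-c_x)+d<m .
\end{equation}
Its {\em framing number} is $\fr=\#\{(x,k)\in\lambda\times\Z:\ \epsilon_x<k<0\}$.

\begin{definition}
For $m>0$ define
\[
W^m(\lambda)=\sum_{\text{fillings of }\lambda}q^{|\pi|}\,\h^{\fr-\att}\,X^w .
\]
\end{definition}

\begin{example}\label{ex:small}
If $m<1/n$, both statistics vanish and $W^m(\lambda)=s_\lambda[X/(1-q)]$. The same equality holds for every $m$ when $\h=1$.
\end{example}

\begin{example}
Let $\lambda=(1,1)$ and $1/2<m<1$. Here $\fr=0$. If $x$ is the first box and $y$ the second, then $\att=1$ when $p_y\geq p_x+1$, and $\att=0$ otherwise. Sorting by $\pi_y-\pi_x$ we obtain
\begin{align*}
W^m(1,1)&=\frac1{1-q^2}\Big(s_{11}+q\,(s_{11}+\h^{-1}s_2)+\frac{q^2\h^{-1}}{1-q}(s_{11}+s_2)\Big)\\
&=\widehat H_{11}+\frac{q^3(\h-1)}{\h(\h-q^2)}\,\widehat H_2 .
\end{align*}
The last coefficient has $\deg=1$ and $\ord=3$, and $c_{\lambda\mu}=2$. So axiom (iii) holds.
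\end{example}

\subsection{\texorpdfstring{$W$}{W} functions are stable envelopes}
For a filling with $\pi=0$ no triple has $k=0$. Hence $\att-\fr$ takes the same value on all such fillings. Call it $\kappa(m,\lambda)$.

\begin{theorem}\label{thm:main}
For every partition $\lambda$ and every irrational $m>0$,
\[
\Stab^m(\lambda)=\h^{\kappa(m,\lambda)}\,W^m(\lambda).
\]
\end{theorem}

The proof occupies \S\ref{sec:ties} and \S\ref{sec:proof}.

\subsection{Schur positivity}
Take skew shapes $\nu^1,\dots,\nu^r$ and real numbers $o_1,\dots,o_r$ that are distinct modulo $\Z$. Give $x\in\nu^j$ the adjusted content $\tilde c_x=c_x+o_j$. The LLT polynomial of these data, in the form of \cite[\S3]{HHL}, is
\[
\mathcal G(X;\h)=\sum_w\h^{\inv(w)}X^w,\qquad \inv(w)=\#\{(x,y):0<\tilde c_y-\tilde c_x<1,\ w_x>w_y\},
\]
where $w$ runs over tuples of semistandard tableaux. Grojnowski and Haiman proved that its Schur coefficients lie in $\N[\h]$ \cite{GH}. We use their theorem only in the next statement.

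\begin{corollary}\label{cor:positivity}
For $m>0$, the Schur coefficients of $\Stab^m(\lambda)$ lie in $\N[[q]][\h^{\pm1}]$. Thus, up to an overall monomial, they are power series in $q,t$ with nonnegative integer coefficients.
\end{corollary}

\begin{proof}
A filling is a reverse plane partition $\pi$ together with a semistandard tableau on each skew shape $\pi^{-1}(j)$. Put $o_j=j/m$, so that $\tilde c_x=\epsilon_x/m$. For fixed $\pi$, neither $\fr$ nor $\att+\inv$ depends on $w$. So Theorem~\ref{thm:main} takes the form \eqref{eq:intro}. Both statistics are bounded in terms of $m$ and $n$.
\end{proof}

\section{Ties and wall crossing}\label{sec:ties}

In this section we fix $N\geq2$ and $D\geq0$. The letters $\beta,\gamma$ denote vectors in $\N^N$ with sum $D$.

\subsection{The \texorpdfstring{$\Wt$}{W-tilde} function}
A {\em configuration} of type $\beta$ consists of $N$ sequences of positions, called {\em ties},
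\[
(0,i)=p_{i,0}\leq p_{i,1}\leq\dots\leq p_{i,\beta_i},\qquad i=1,\dots,N .
\]
There is no condition between different ties. The cell $x=(i,c)$ has {\em level} $c_x=c$. Given $m>0$ and $\delta\in\R^N$, put $\delta_x=\delta_i$ and $\epsilon_x=mc_x+\pi_x+\delta_x$. The attack number of all the cells, including those of level $0$, counts the triples $(x,y,d)$ such that
\begin{equation}\label{eq:triples2}
p_y\geq p_x+d,\qquad 0<m(c_y-c_x)+d+\delta_y-\delta_x<m .
\end{equation}
With variables $z_1,z_2,\dots$ define
\[
\Wt_\beta=\sum_{\text{configurations of type }\beta}q^{|\pi|}\,\h^{-\att}\prod_{c_x\geq1}z_{w_x}.
\]

\subsection{Walls}
We consider two kinds of walls in the space $\R\times\R^N$ of all pairs $(m,\delta)$, with no restriction on the sign of $m$. Each wall $H$ has a positive side and an invertible matrix $R_H$. We describe $R_H$ by the relation $F^+=R_HF^-$ between vectors $F^\pm=(F^\pm_\beta)$.

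A wall of the first kind is
\[
H(i,j,k,l)=\{mk+\delta_j-\delta_i=l\},
\]
where $i\neq j$, $l\in\Z$, $0\leq k\leq D+1$, and $i<j$ if $k=0$. Its positive side is $mk+\delta_j-\delta_i>l$. Given $\beta$, put $u=\beta_i$ and $v=\beta_j-k$. Let $\beta'$ be obtained from $\beta$ by setting $\beta'_i=v$ and $\beta'_j=u+k$. The relation is
\begin{equation}\label{eq:R}
F^+_\beta=\begin{cases}
F^-_\beta&\text{if }v<0\text{ or }u<v,\\
\h^{-1}F^-_\beta&\text{if }u=v,\\
\h^{-1}F^-_\beta+(\h^{-1}-1)\,q^{l(u-v)}F^-_{\beta'}&\text{if }u>v\geq0.
\end{cases}
\end{equation}

A wall of the second kind is $\{m=m_0\}$, where $m_0$ is rational with denominator at most $D+1$. Its positive side is $m>m_0$. Its matrix is diagonal, with entries $\h^{-\#\{(i,c):\,1\leq c\leq\beta_i,\ cm_0\in\Z\}}$.

The components of the complement of the walls are called {\em chambers}. By \eqref{eq:triples2}, for $m>0$ the function $\Wt_\beta$ depends only on the chamber $C$ of $(m,\delta)$, and we write $\Wt^C_\beta$.

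Put $\mathcal E_{m,\delta}(\beta)=m\sum_i\binom{\beta_i}2+\sum_i\delta_i\beta_i$. Then $\mathcal E_{m,\delta}(\beta')-\mathcal E_{m,\delta}(\beta)=(u-v)(mk+\delta_j-\delta_i)$. So the exponent of $q$ in \eqref{eq:R} is
\begin{equation}\label{eq:energy}
l(u-v)=\mathcal E_{m,\delta}(\beta')-\mathcal E_{m,\delta}(\beta)\qquad\text{for any }(m,\delta)\in H(i,j,k,l).
\end{equation}

\subsection{The case of two ties}
Consider the convex region
\[
\mathcal R=\{(m,\delta):\ m>0,\ \ -1<\delta_j-\delta_i<m\text{ for all }i<j\}.
\]
It is bounded by walls.

\begin{proposition}\label{prop:wall}
If $C^-,C^+\subset\mathcal R$ are adjacent chambers on the two sides of a wall $H$, then $\Wt^{C^+}=R_H\Wt^{C^-}$.
\end{proposition}

\begin{proof}
A wall of the second kind affects only the triples with $x,y$ in one tie. For these the first condition in \eqref{eq:triples2} follows from the second if $c_y>c_x$, and contradicts it otherwise. So their number is $\sum_i\sum_{c=1}^{\beta_i}\lfloor mc\rfloor$, and the claim follows.

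Let $H=H(i,j,k,l)$. We align the ties $i$ and $j$ by putting
\[
A_c=p_{i,c}\quad(0\leq c\leq u),\qquad B_c=p_{j,c+k}+l\quad(-k\leq c\leq v).
\]
Since $H$ meets $\mathcal R$, we have $l\geq0$ if $i<j$, and $l>0$ if $i>j$. In both cases $A_0<B_{-k}$. Let $\att^\pm$ be the attack number in $C^\pm$. From \eqref{eq:triples2},
\begin{equation}\label{eq:jump}
\att^+-\att^-=\sum_c\sgn(B_c-A_c)+\#\{c:A_{c+1}\geq B_c\}-\#\{c:B_{c+1}\geq A_c\},
\end{equation}
where each term is taken over the $c$ for which it is defined, and $\sgn(B_c-A_c)$ records the comparison of the two positions. Only $c\geq0$ contributes, as $A_0<B_{-k}$. If $v<0$, then \eqref{eq:jump} vanishes and we are done.

Let $v\geq0$. If $u=v$, put $L=u$. Otherwise put $L=\min(u,v)+1$ and give the shorter sequence the value $\infty$ at $L$. This adds two cancelling terms to \eqref{eq:jump}. For $0\leq c<L$, say that there is a {\em cut} after $c$ if
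\[
\min(A_{c+1},B_{c+1})\geq\max(A_c,B_c).
\]
The cuts divide $\{0,\dots,L\}$ into blocks. At a cut, the contributions of $c$ to the last two terms of \eqref{eq:jump} cancel. If there is no cut after $c$, then $\sgn(B_c-A_c)=\sgn(B_{c+1}-A_{c+1})\neq0$, and those two terms contribute $-\sgn(B_c-A_c)$. Therefore each block has a sign, and $\att^+-\att^-$ is the sum of these signs. The first block has sign $+1$. The last block has sign $+1$ if $u>v$, and $-1$ if $u<v$.

We may exchange $A$ and $B$ on any block other than the first, letting the rest of the longer sequence follow the last block. The result is again a configuration. Its type changes, from $\beta$ to $\beta'$, only if the block is the last one and $u\neq v$. Call two configurations equivalent if they are related by such exchanges. The monomial in $z$ and the number $|\pi|+l\beta_j$ are constant on each class.

We claim that $\frac12(\att^++\att^-)$ is also constant on each class. At a generic point of the common facet of $C^\pm$, count the triples of Definition~\ref{def:att}, giving weight $\frac12$ to those with $\epsilon_y-\epsilon_x\in\{k,k+m\}$. The result depends only on the multiset of pairs $(\epsilon_x,w_x)$, which an exchange preserves. It exceeds $\frac12(\att^++\att^-)$ by the constant $D+N/2$, which comes from $x=y$ and from consecutive cells of a tie. This proves the claim.

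Now sum over a class. Each block whose nonzero sign can be chosen freely gives a factor $\h^{1/2}+\h^{-1/2}$, on either side of the wall. If $u=v$, the class contributes $\Pi\h^{\mp1/2}$ to $\Wt_\beta^{C^\pm}$, with $\Pi$ independent of the side. If $u>v$, its contributions to $q^{l\beta_j}\Wt^{C^\pm}_\beta$ and $q^{l\beta'_j}\Wt^{C^\pm}_{\beta'}$ are respectively
\begin{equation}\label{eq:class}
\Pi\h^{\mp1/2}\text{ and }0\quad\text{if there is no cut},\qquad
\Pi\h^{\mp1}\text{ and }\Pi\quad\text{if there is a cut}.
\end{equation}
These satisfy \eqref{eq:R} both for $\beta$ and for $\beta'$. The latter covers the case $u<v$.
\end{proof}

\subsection{The functionals of a chamber}
Let $C_0\subset\mathcal R$ be the chamber containing the points with $\delta_1>\dots>\delta_N>\delta_1-\frac12$ and with $m>0$ very small compared to the differences $\delta_i-\delta_{i+1}$. There $\att=0$, so $\Wt$ is a product of one-tie functions. Namely, $\Wt^{C_0}_\beta$ is the coefficient of $y^\beta$ in
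\begin{equation}\label{eq:Phi}
\Phi=\Omega\Big[\frac{YZ}{1-q}\Big]\prod_{1\leq j<i\leq N}(1-z_jy_i),\qquad Y=y_1+\dots+y_N,\quad Z=z_1+z_2+\cdots.
\end{equation}
Let $V$ be the space of homogeneous polynomials of degree $D$ in $y_1,\dots,y_N$ over $\Q(q,\h)$. A functional on homogeneous polynomials is applied to a series through the component of the right degree.

\begin{proposition}\label{prop:flat}
There are bases $\psi^C=(\psi^C_\beta)$ of $V^*$, one for each chamber in $\R\times\R^N$, such that $\psi_\beta^{C_0}$ is the coefficient of $y^\beta$, and $\psi^{C^+}=R_H\psi^{C^-}$ across every wall. For $C\subset\mathcal R$ we have $\Wt^C_\beta=\psi^C_\beta(\Phi)$.
\end{proposition}

\begin{proof}
We must show that the product of the matrices $R_H^{\pm1}$ along a generic closed path is the identity. At $q=0$ we have $\Wt_\beta^{C_0}=\prod_ih_{\beta_i}(z_i,z_{i+1},\dots)$, with leading monomial $z^\beta$. So the $\Wt^{C_0}_\beta$ are linearly independent over $\Q(q,\h)$, and Proposition~\ref{prop:wall} gives the claim for paths in $\mathcal R$.

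Translation by $(m_1,\nu)\in\Z\times\Z^N$ preserves the arrangement of walls. By \eqref{eq:energy}, it conjugates all the matrices $R_H$ by the diagonal matrix $q^{\mathcal E_{m_1,\nu}(\beta)}$. Any closed path can be translated into $\mathcal R$: take the differences $\nu_{i+1}-\nu_i$ large, and then $m_1$ large. The last assertion follows from \eqref{eq:Phi} and Proposition~\ref{prop:wall}.
\end{proof}

For irrational $m$, of either sign, write $\psi^m_\beta$ for the functionals of the chamber containing $(m,\delta)$ with $\delta_1>\dots>\delta_N$ all very close to $0$. For $m>0$ this chamber lies in $\mathcal R$.

\subsection{Hecke operators}
Two families of bases that obey the same wall crossing relations on a convex region differ by a single operator. This produces two kinds of operators on $V$.

Let $\mathbf e$ be the translation $\delta_N\mapsto\delta_N+1$. By \eqref{eq:energy} there is an operator $\mathsf Y$ with
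\begin{equation}\label{eq:Y}
\psi^C_\beta\circ\mathsf Y=q^{\beta_N}\psi_\beta^{C+\mathbf e}\qquad\text{for all }C.
\end{equation}
The transposition $\sigma_i=(i,i+1)$, acting on $\delta$ and on $\beta$, respects all walls, sides and matrices, except those of the walls $H(i,i+1,0,l)$. So there is an operator $\mathsf T_i$ with $\psi^C_\beta\circ\mathsf T_i=\psi^{\sigma_iC}_{\sigma_i\beta}$ for all $C$ in the strip $0<\delta_i-\delta_{i+1}<1$.

The chamber of $\psi^m$ is separated from its image under $\sigma_i$ only by $H(i,i+1,0,0)$. So \eqref{eq:R} shows that, for $g\in V$ and any irrational $m$,
\begin{equation}\label{eq:eigen}
\begin{aligned}
\mathsf T_ig=\h^{-1}g&\iff\psi^m_\beta(g)=\h\,\psi^m_{\sigma_i\beta}(g)\text{ whenever }\beta_i>\beta_{i+1},\\
\mathsf T_ig=-g&\iff\psi^m_\beta(g)=-\psi^m_{\sigma_i\beta}(g)\text{ for all }\beta.
\end{aligned}
\end{equation}

For very small $m>0$ and $i<j$, the walls $H(i,j,k,0)$ and $H(j,i,k,0)$ cluster around $\delta_i=\delta_j$. Let $G_{ij}$ be the operator on $V$ whose matrix in the monomial basis is the product of the $R_H^{\pm1}$ for crossing this cluster from $\delta_i>\delta_j$ to $\delta_i<\delta_j$. It is one fixed operator in two variables, applied to $y_i,y_j$. Taking $C=C_0$ gives $\mathsf T_i=\sigma_iG_{i,i+1}$.

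\begin{lemma}\label{lem:T}
If $f$ is symmetric in $y_i,y_{i+1}$ and of the appropriate degree, then $\mathsf T_if=\h^{-1}f$ and $\mathsf T_i\big((y_i-\h y_{i+1})f\big)=-(y_i-\h y_{i+1})f$.
\end{lemma}

\begin{proof}
We may assume $N=2$. Let $m>0$ be very small, write $\psi_{uv}=\psi^m_{(u,v)}$, and let $g_{uv}$ be the coefficient of $y_1^uy_2^v$ in $g$. Starting from $C_0$ we reach the chamber of $\psi^m$ by crossing $H(1,2,k,0)$ for $k=D+1,\dots,1$ in this order. When $F_{\beta'}$ occurs in the last line of \eqref{eq:R}, it is no longer changed by that wall or by the later ones. Hence
\[
\psi_{vu}(g)=\h^{-u}g_{vu}+S_{uv}\quad(u\leq v),\qquad
\h\,\psi_{uv}(g)=\h^{-u}g_{uv}+S_{uv}\quad(u<v),
\]
where $S_{uv}=(1-\h)\sum_{j=1}^u\h^{-j}\psi_{u-j,v+j}(g)$. For symmetric $g$ this gives the first condition of \eqref{eq:eigen}.

For $g=(y_1-\h y_2)f$ we have $g_{uv}=f_{u-1,v}-\h f_{u,v-1}$, and we claim that
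\[
\psi_{uv}(g)=-\psi_{vu}(g)=\h^{-u}(f_{u-1,v}-f_{u,v-1})\qquad(u\leq v).
\]
By induction on $u$, the sum $S_{uv}$ telescopes to $(\h-1)\h^{-u}f_{u-1,v}$. Substituting this in the two formulas above proves the claim, and with it the second condition of \eqref{eq:eigen}.
\end{proof}

Put $\Delta_\h=\prod_{i<j}(y_i-\h y_j)$, $\Delta=\Delta_1$, $\Alt=\sum_{\sigma\in S_N}\sgn(\sigma)\sigma$, and $[N]!=\sum_{\sigma\in S_N}\h^{\ell(\sigma)}$. Then $\Alt\Delta_\h=[N]!\,\Delta$ by \cite[III (1.4)]{Mac}. Recall from \cite[VI.3--4]{Mac} that the Macdonald operator
\[
\mathsf Df=\sum_{i=1}^N\prod_{j\neq i}\frac{t^{-1}y_i-y_j}{y_i-y_j}\ f(y_1,\dots,qy_i,\dots,y_N)
\]
satisfies $\mathsf DP_\mu=\mathsf d_\mu P_\mu$, with the distinct eigenvalues $\mathsf d_\mu=\sum_iq^{\mu_i}t^{i-N}$.

\begin{lemma}\label{lem:Y}
If $f$ is symmetric and $\Delta_\h f\in V$, then $\Alt\big(\mathsf Y(\Delta_\h f)\big)=\h^{N-1}[N-1]!\;\Delta\cdot\mathsf Df$.
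\end{lemma}

\begin{proof}
On the way from $C_0$ to $C_0+\mathbf e$, the coordinate $\delta_N$ passes $\delta_{N-1},\dots,\delta_1$ in turn. So $\mathsf Y$ is $G_{1N}\cdots G_{N-1,N}$ followed by $y_N\mapsto qy_N$. By Lemma~\ref{lem:T}, applied successively, each $G_{jN}$ acts as minus the transposition $(j,N)$. Thus the product sends $\Delta_\h f$ to $(-1)^{N-1}\Delta_\h(y_N,y_1,\dots,y_{N-1})f$, and
\[
\mathsf Y(\Delta_\h f)=\Delta_\h(y_1,\dots,y_{N-1})\prod_{j<N}(\h y_j-qy_N)\cdot f(y_1,\dots,y_{N-1},qy_N).
\]
Antisymmetrize first over $S_{N-1}$ and then over its cosets, and use $q/\h=t^{-1}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

From now on $N=n$, $\rho=(n-1,\dots,1,0)$ and $D=n+\binom n2$.

\subsection{Fusion}
For a symmetric polynomial $f(y_1,\dots,y_n)$ of degree $n$ and a partition $\lambda$ of $n$, define
\[
\phi^m_\lambda(f)=\psi^m_{\lambda+\rho}(\Delta_\h f).
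\]
By Lemma~\ref{lem:T} and \eqref{eq:eigen}, $\psi^m_\gamma(\Delta_\h f)$ is antisymmetric in $\gamma$. So
\begin{equation}\label{eq:restrict}
\psi^m_\gamma(\Delta_\h f)=\begin{cases}\sgn(\sigma)\,\phi^m_\nu(f)&\text{if }\gamma=\sigma(\nu+\rho),\\0&\text{if }\gamma\text{ has a repeated entry.}\end{cases}
\end{equation}
By the same two statements, the functional
\[
L^m_\lambda=\sum_{\sigma\in S_n}(-\h)^{\ell(\sigma)}\psi^m_{\sigma(\lambda+\rho)}
\]
kills every polynomial fixed by some $\sigma_i$. Hence $L^m_\lambda(g)$ depends only on $\Alt g$. Since $L^m_\lambda(\Delta_\h f)=[n]!\,\phi^m_\lambda(f)$ and $\Alt(\Delta_\h f)=[n]!\,\Delta f$, we conclude that
\begin{equation}\label{eq:L}
L^m_\lambda(g)=\phi^m_\lambda\big(\Delta^{-1}\Alt g\big)\qquad\text{for all }g\in V.
\end{equation}

\begin{proposition}\label{prop:fusion}
For irrational $m>0$ we have $W^m(\lambda)\doteq\phi^m_\lambda\big(\Omega[XY/(1-q)]\big)$.
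\end{proposition}

\begin{proof}
Row operations in a determinant give $\Alt\prod_{j<i}(1-z_jy_i)=z^\rho\Delta$. So \eqref{eq:Phi}, \eqref{eq:L} and Proposition~\ref{prop:flat} yield
\begin{equation}\label{eq:fused}
\sum_{\sigma\in S_n}(-\h)^{\ell(\sigma)}\Wt_{\sigma(\lambda+\rho)}=z^\rho\,\phi^m_\lambda\Big(\Omega\Big[\frac{YZ}{1-q}\Big]\Big),
\end{equation}
with $\Wt$ taken in the chamber of $\psi^m$. We evaluate the left side in three steps.

\smallskip\noindent{\em Cancellation.} Our chamber is adjacent to each wall $H(i,i+1,0,0)$, on its negative side. So cuts and equivalence classes are defined for each pair of ties $i,i+1$. Suppose that some such pair has a cut, and let $(c,i)$ be lexicographically minimal such that the pair $i,i+1$ has a cut after $c$.

Exchanges between the ties $i,i+1$ alter only levels above $c$. They preserve the cuts of this pair, and all cuts after levels below $c$. The pair $i-1,i$ has no earlier cut, so it has a cut after $c$ exactly when $p_{i-1,c+1}\geq p_{i,c}$, and this condition is not altered either. Thus $(c,i)$ is the same for the whole class. By \eqref{eq:class}, the class contributes a multiple of $\Pi\h-\h\Pi=0$ to \eqref{eq:fused}.

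\smallskip\noindent{\em Freezing.} The remaining configurations have no cuts. They have type $\lambda+\rho$ and satisfy $p_{i,c+1}<p_{i+1,c}$. For $c\leq n-i$, the chain
\[
(0,i)\leq p_{i,c}<p_{i+1,c-1}<\dots<p_{i+c,0}=(0,i+c)
\]
forces $p_{i,c}=(0,i)$. Call these cells frozen; they contribute $z^\rho$. Identify the cell $(i,n-i+j)$ with the box $(i,j)$ of $\lambda$. The cells that are not frozen then form an arbitrary filling of $\lambda$. Divide \eqref{eq:fused} by $z^\rho$, set $z_1=\dots=z_n=0$, and put $X_w=z_{n+w}$. Now every box has a larger label than every frozen cell.

\smallskip\noindent{\em The framing term.} Consider first the triples \eqref{eq:triples2} with $d=0$. Either $c_y=c_x$ and $y$ lies in an earlier tie than $x$, and then $p_y<p_x$. Or $c_y=c_x+1$ and $y$ lies in a later tie, and then $p_y>p_x$. So the number of these triples does not depend on the filling.

The other triples may be counted with $\delta=0$. Subtract $mn$ from every $\epsilon_x$. Then the boxes have the values $\epsilon_x$ of \S\ref{sec:formula}, and for $1\leq j\leq n$ there are $j$ frozen cells with $\epsilon=-mj$. Pairs of boxes give the attack number of the filling, and pairs of frozen cells give a constant.

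Let $y$ be a box and $x$ a frozen cell with $\epsilon_x=-mj$. In Definition~\ref{def:att}, the triple $(x,y,k)$ counts when $k\geq0$ and $m(j-1)<k-\epsilon_y<mj$. The triple $(y,x,-k)$ counts when $k<0$ and $mj<k-\epsilon_y<m(j+1)$; this cannot happen for $j=n$, because $\epsilon_y+mn>0$. So an integer $k$ with
\[
m(j-1)<k-\epsilon_y<mj,\qquad1\leq j\leq n,
\]
contributes $j$ if $k\geq0$, and $j-1$ if $k<0$. The sum of $j$ over all these $k$ depends only on $\epsilon_y$ modulo $\Z$, hence not on the filling. Every integer $k$ with $\epsilon_y<k<0$ is among them, since $k-\epsilon_y\in m\Z$ would force $k=\pi_y\geq0$. Thus the mixed pairs contribute a constant minus $\fr$, and the proposition follows.
\end{proof}

By Example~\ref{ex:small} and \eqref{eq:cauchy}, the proposition shows in particular that
\begin{equation}\label{eq:base}
\phi^m_\lambda(f)\doteq\text{the coefficient of $s_\lambda$ in $f$},\qquad\text{if }0<m<1/n.
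\end{equation}

\subsection{The axioms}
Slopes of both signs are needed in the next lemma.

\begin{lemma}\label{lem:degrees}
Let $m\neq m'$ be irrational.
\begin{enumerate}
\item We have $\phi^m_\lambda=\sum_{\nu\unrhd\lambda}U_{\lambda\nu}\phi^{m'}_\nu$ with $U_{\lambda\nu}\in\Z[q^{\pm1},\h^{\pm1}]$ and $U_{\lambda\lambda}\doteq1$. All exponents of $q$ in $U_{\lambda\nu}$ lie between $mc_{\lambda\nu}$ and $m'c_{\lambda\nu}$.
\item We have $\phi^m_\lambda\circ\mathsf D=\sum_{\nu\unrhd\lambda}\mathsf D_{\lambda\nu}\phi^m_\nu$ with $\mathsf D_{\lambda\nu}\in\Q(\h)[q^{\pm1}]$. All exponents of $q$ in $\mathsf D_{\lambda\nu}$ differ from $mc_{\lambda\nu}$ by at most a constant depending only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $c(\beta)=\sum_i\binom{\beta_i}2$, so that $c(\nu+\rho)-c(\lambda+\rho)=c_{\lambda\nu}$. The diagonal entries of $R_H^{\pm1}$ are powers of $\h$. The other nonzero entries are in places $(\beta,\beta')$ and lie in $q^{l(u-v)}\Z[\h^{\pm1}]$. If $k=0$, then $\beta'$ is a permutation of $\beta$. If $k\geq1$, then $\beta'_i<\min(\beta_i,\beta_j)$, so the decreasing rearrangement of $\beta'$ strictly dominates that of $\beta$.

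(1) Move from $(m',\delta)$ to $(m,\delta)$, with $\delta$ generic and very small. The walls of the first kind that we cross have $k\geq1$, and $l/k$ lies between $m$ and $m'$. For them $l(u-v)=\frac lk\big(c(\beta')-c(\beta)\big)$. Multiply the matrices and apply \eqref{eq:restrict}.

(2) Move from $(m,\delta)$ to its translate by $\mathbf e$. For each $(i,j,k)$ we cross at most one wall. By \eqref{eq:energy}, each exponent $l(u-v)$ differs from $m\big(c(\beta')-c(\beta)\big)$ by an amount bounded independently of $m$. By \eqref{eq:Y}, the same then holds for the entries of the matrix of $\mathsf Y$ in the basis $\psi^m$. Lemma~\ref{lem:Y} and \eqref{eq:L} give
\[
\h^{n-1}[n-1]!\;\phi^m_\lambda(\mathsf Df)=L^m_\lambda\big(\mathsf Y(\Delta_\h f)\big).
\]
Expand the right side with this matrix and apply \eqref{eq:restrict}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For any irrational $m$ put $M^m_{\lambda\mu}=\phi^m_\lambda(P_\mu)$. By \eqref{eq:base} and Lemma~\ref{lem:degrees}(1), this vanishes unless $\mu\unrhd\lambda$, and $M^m_{\lambda\lambda}\doteq1$. Evaluating Lemma~\ref{lem:degrees}(2) on $P_\lambda$ gives $\mathsf D_{\lambda\lambda}=\mathsf d_\lambda$. Evaluating it on $P_\mu$ gives
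\[
(\mathsf d_\mu-\mathsf d_\lambda)M^m_{\lambda\mu}=\sum_{\lambda\lhd\nu\unlhd\mu}\mathsf D_{\lambda\nu}M^m_{\nu\mu}.
\]
By descending induction on $\lambda$, there is a constant $K>0$, independent of $m$, such that
\begin{equation}\label{eq:rough}
\ord M^m_{\lambda\mu}\geq mc_{\lambda\mu}-K,\qquad\deg M^m_{\lambda\mu}\leq mc_{\lambda\mu}+K .
\end{equation}

We remove $K$ by using $M^m_{\lambda\mu}=\sum_\nu U_{\lambda\nu}M^{m'}_{\nu\mu}$. Take $m'>m+K$. Then $\ord U_{\lambda\nu}\geq mc_{\lambda\nu}$. Also $\ord M^{m'}_{\nu\mu}\geq mc_{\nu\mu}$: this follows from \eqref{eq:rough} for $\nu\lhd\mu$, as $c_{\nu\mu}\geq1$, and is trivial for $\nu=\mu$. Hence $\ord M^m_{\lambda\mu}\geq mc_{\lambda\mu}$. Taking $m'<m-K$ gives $\deg M^m_{\lambda\mu}\leq mc_{\lambda\mu}$ in the same way.

Now let $m>0$ and $0<m'<\min(m,1/n)$. By Proposition~\ref{prop:fusion} and \eqref{eq:cauchy},
\[
W^m(\lambda)\doteq\sum_\mu M^m_{\lambda\mu}\widehat H_\mu=\sum_{\nu\unrhd\lambda}U_{\lambda\nu}\,\phi^{m'}_\nu(s_\nu)\,s_\nu\Big[\frac X{1-q}\Big],
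\]
where $\phi^{m'}_\nu(s_\nu)\doteq1$ by \eqref{eq:base}. So the axioms of Definition~\ref{def:stab} hold up to a power of $\h$, and $\Stab^m(\lambda)\doteq W^m(\lambda)$. For $\nu\neq\lambda$ all exponents of $q$ in $U_{\lambda\nu}$ are positive, so $\Stab^m(\lambda)=s_\lambda$ at $q=0$. Since $W^m(\lambda)=\h^{-\kappa(m,\lambda)}s_\lambda$ at $q=0$, the power of $\h$ is the stated one.
\end{proof}

\section{Application: the Oblomkov--Rasmussen--Shende conjecture for torus knots}\label{sec:knots}

Let $a\geq1$ be coprime to $n$, and put $g=(a-1)(n-1)/2$. Let $C$ be the germ $y^n=x^a$, with local ring $\C[[s^n,s^a]]$, maximal ideal $\mathfrak m$ and semigroup $\Gamma=\N a+\N n$. The scheme $C^{[l\leq l+r]}$ in \eqref{eq:ORS} parametrizes pairs of ideals $\mathcal I\supset\mathcal J\supset\mathfrak m\mathcal I$ of colengths $l$ and $l+r$. The weight polynomial is normalized by $\mathfrak w(\mathbb A^1)=\mathbf t^2$. We use the variables
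\[
q=\mathbf q^2,\qquad\h=qt=\mathbf t^{-2},\qquad\xi=\mathbf a^2\mathbf t .
\]

Let $E_{a,n}$ be the symmetric function of degree $n$ obtained by applying to $1$ the generator of slope $a/n$ of the elliptic Hall algebra \cite{GN15}. We normalize it as in the rational shuffle theorem, so that $E_{1,n}=e_n$ and $E_{a+n,n}=\nabla E_{a,n}$. We need three known results.

\begin{itemize}
\item[(A)] (Mellit \cite{Mel21,Mel22}.) The Schur coefficients of $E_{a,n}$ are polynomials in $q,t$, and $\langle E_{a,n},e_n\rangle=\sum q^{\mathrm{dinv}}t^{\mathrm{area}}$ is the rational $q,t$-Catalan number. In particular $t^{-g}\langle E_{a,n},e_n\rangle=1$ at $q=0$, with $\h$ fixed. Up to the normalizing monomial, the Poincar\'e series of the unreduced triply graded homology of the $(a,n)$ torus knot is
\[
\mathcal P_{a,n}=\frac{t^{-g}}{1-q}\sum_{r=0}^n\xi^r\,\langle E_{a,n},e_{n-r}h_r\rangle .
\]

\item[(B)] (Negu\c t's Pieri rule \cite{Neg}, for one ribbon added to the empty partition; see also \cite{GN17}.) Let $m$ be irrational and slightly larger than $a/n$, and put $\lambda^r=(r+1,1^{n-1-r})$. There are integers $j_r$ such that, up to a sign and a monomial in $q,t$,
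\[
\frac{E_{a,n}}{1-q}=\sum_{r=0}^{n-1}(-1)^r\,\h^{j_r}q^{ar}\,\Stab^m(\lambda^r).
\]

\item[(C)] (Oblomkov--Rasmussen--Shende \cite[\S3]{ORS}.) The scheme $C^{[l\leq l+r]}$ is a disjoint union of affine spaces. They are indexed by the semigroup ideals $I\subset\Gamma$ of colength $l$, together with a set $S$ of $r$ minimal generators of $I$. With $J=I\setminus S$, the dimension of the cell is
\[
\sum_{\gamma\in S}\#(\Gamma_{>\gamma}\setminus I)+\sum_{\gamma\notin S}\#(\Gamma_{>\gamma}\setminus J)-\sum_\sigma\#(\Gamma_{>\sigma}\setminus J).
\]
Here $\gamma$ runs over the minimal generators of $I$ and $\sigma$ over the degrees of the syzygies, so that $\sum s^\gamma-\sum s^\sigma=(1-s^a)(1-s^n)\sum_{i\in I}s^i$.
\end{itemize}

\begin{theorem}\label{thm:ORS}
For all coprime $a,n$ we have $Z_C=\mathcal P_{a,n}$. That is, the Oblomkov--Rasmussen--Shende conjecture holds for all torus knots.
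\end{theorem}

Consider sequences of positions $p_c=(\pi_c,w_c)$, $c\in\Z$, with $p_{c+n}=p_c-a$ and $\pi_0\geq0$. At the slope $m_0=a/n$, the number $\epsilon_c=m_0c+\pi_c$ and the label $w_c$ depend only on $c$ modulo $n$. So such a sequence defines $n$ cells, and hence $\att$, $\fr$ and $X^w$ at slope $m_0$. Let $\mathcal S_r$ be the set of sequences with
\[
p_0\leq p_1\leq\dots\leq p_r>p_{r+1}>\dots>p_n,
\]
and put
\[
\Sigma_r=\sum_{\mathcal S_r}q^{\pi_{r-n+1}+\dots+\pi_r}\,\h^{\fr-\att}X^w .
\]
Note that $\mathcal S_n$ is empty.

\begin{lemma}\label{lem:hooks}
Up to a sign and a monomial in $q,t$, we have $\Sigma_0=E_{a,n}/(1-q)$.
\end{lemma}

\begin{proof}
Take $m$ as in (B). The hook $\lambda^r$ has one box of each content $r-n+1,\dots,r$. Extending periodically identifies its fillings with $\mathcal S_r\sqcup\mathcal S_{r+1}$, according to whether $p_r>p_{r+1}$ or not.

Raising the slope from $m_0$ to $m$ does not change $\fr$. Since $a$ and $n$ are coprime, the second condition in \eqref{eq:triples} changes for just one triple, namely $c_x=r$, $c_y=r-n+1$, $d=a$, for which it becomes true. The first condition for this triple reads $p_{r+1}\geq p_r$. Therefore $W^m(\lambda^r)=\Sigma_r+\h^{-1}q^a\Sigma_{r+1}$. By Theorem~\ref{thm:main},
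\[
\Sigma_0=\sum_{r=0}^{n-1}(-1)^r\,\h^{-r-\kappa(m,\lambda^r)}q^{ar}\,\Stab^m(\lambda^r).
\]

Up to adding a constant to all $\pi_c$, only finitely many sequences $\pi$ occur in $\mathcal S_0$. Adding a constant preserves $\att$, and $\fr=0$ once the constant is large. So $(1-q^n)\Sigma_0$ is a polynomial in $q$. Thus both $\Sigma_0$ and the sum in (B) have at most a simple pole at $q=1$.

It remains to show that such a combination $F=\sum_r\alpha_r(\h)\,q^{ar}\Stab^m(\lambda^r)$, with $\alpha_r\in\Q(\h)$, is determined by $\alpha_0$. Suppose that $\alpha_0=0$ and $F\neq0$. Rescale so that the $\alpha_r$ are polynomials, not all vanishing at $\h=1$. By axiom (i), the coefficient in $F$ of the power sum indexed by $\mu$ is a Laurent polynomial in $q,\h$ divided by $\prod_i(1-q^{\mu_i})$. For $\mu\neq(n)$ this Laurent polynomial must vanish at $q=1$. At $\h=1$ we have $\Stab^m(\lambda^r)=s_{\lambda^r}[X/(1-q)]$, by Example~\ref{ex:small}. So $\sum_r\alpha_r(1)s_{\lambda^r}$ is a nonzero multiple of the $n$-th power sum. That power sum involves $s_{1^n}$, which contradicts $\alpha_0=0$.
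\end{proof}

\begin{lemma}\label{lem:cells}
We have $Z_C=\sum_r\xi^r\langle\Sigma_0,e_{n-r}h_r\rangle$.
\end{lemma}

\begin{proof}
For $-n<c\leq0$ put $b_c=n\epsilon_c+a(n-1)=a(n-1+c)+n\pi_c$, and let $I=\bigcup_c(b_c+\N n)$. The least elements of $\Gamma$ in the residue classes modulo $n$ are $0,a,\dots,(n-1)a$. So the conditions $\pi_c\geq0$ say that $I\subset\Gamma$, and the conditions $\pi_c\geq\pi_{c+1}$ say that $I+a\subset I$. This identifies the weakly decreasing sequences $\pi$ with the ideals $I$ of $\Gamma$, and the exponent of $q$ in $\Sigma_0$ with the colength.

Fix $I$, and list the $n$ cells by increasing $b_x$. The labels must satisfy $w_x>w_y$ whenever $b_y=b_x+a$. This condition and $\att$ depend only on the set of inversions of the word $w$. Moreover $\Sigma_0$ is symmetric by Lemma~\ref{lem:hooks}. In this situation $\langle\Sigma_0,e_{n-r}h_r\rangle$ is the sum of the weights of those permutations $w$ in which $1,\dots,n-r$ occur in decreasing order and the other letters in increasing order \cite[\S2.4]{HHLRU}.

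Such a permutation is determined by the set $S$ of the numbers $b_y$ that carry the $r$ largest letters. For $b_x<b_y$ we have $w_x\leq w_y$ exactly when $b_y\in S$. So the condition on labels says that no element of $S$ has the form $b_x+a$. Equivalently, $S$ consists of minimal generators of $I$. Put $J=I\setminus S$.

The numbers $b_y-nk$ with $k\geq1$, or with $k=0$ and $b_y\in S$, enumerate $\Z\setminus J$. The inequality in Definition~\ref{def:att} reads $b_x<b_y-nk<b_x+a$. Hence
\[
\att=\sum_x\#\big((b_x,b_x+a)\cap(\Z\setminus J)\big).
\]
The least elements of $\Gamma$ in the residue classes modulo $a$ are $nj$ with $0\leq j<a$. So the number of elements of $\Z\setminus\Gamma$ in $(b_x,b_x+a)$ is the number of $j<a$ with $nj>b_x+a$. With $k=j-a$, this is the number of integers $k$ with $\epsilon_x<k<0$. Therefore
\[
\att-\fr=\sum_x\#\big((b_x,b_x+a)\cap(\Gamma\setminus J)\big).
\]

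In (C), replacing $I$ by $J$ in the first sum adds $\binom r2$. Also $\sum s^\gamma-\sum s^\sigma=(1-s^a)\sum_xs^{b_x}$, and $b_x+a\in J$. So the cell of $(I,S)$ has dimension $\att-\fr-\binom r2$. Its contribution to \eqref{eq:ORS} is
\[
\mathbf q^{2l}\,\mathbf a^{2r}\,\mathbf t^{\,r+2(\att-\fr)}=q^l\,\xi^r\,\h^{\fr-\att}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ORS}]
By Lemma~\ref{lem:cells}, $\langle\Sigma_0,e_n\rangle=1$ at $q=0$, since $C^{[0\leq0]}$ is a point. Together with (A), this fixes the sign and the monomial in Lemma~\ref{lem:hooks}:
\[
\Sigma_0=\frac{t^{-g}}{1-q}\,E_{a,n}.
\]
Substituting this in Lemma~\ref{lem:cells} gives $Z_C=\mathcal P_{a,n}$.
\end{proof}

\begin{example}
For the trefoil, $E_{3,2}=s_2+(q+t)s_{11}$, and the theorem gives
\[
Z_C=\frac{(1+\xi)(q+t+\xi)}{t(1-q)}=\frac{1+\mathbf a^2\mathbf t}{1-\mathbf q^2}\,\big(1+\mathbf q^4\mathbf t^2+\mathbf a^2\mathbf q^2\mathbf t^3\big).
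\]
Setting $\mathbf a=0$ recovers the weight polynomials of the punctual Hilbert schemes of the cusp: that of a point for $l\leq1$, and that of a projective line for $l\geq2$. In general, setting $\mathbf a=0$ shows that the Betti numbers of the punctual Hilbert schemes of $y^n=x^a$ are generated by the rational $q,t$-Catalan number times $t^{-g}/(1-q)$.
\end{example}

\end{document}
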